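\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newtheorem*{Def}{Definition}

\begin{document}

\title{Aspherical knots and knot manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed connected PL manifold of dimension at least 3
contains a connected submanifold of codimension 2 whose exterior is aspherical,
with aspherical and $\pi_1$-injective boundary.
The same holds for compact manifolds with aspherical boundary.
Hence every such closed manifold $M$ is the quotient of an aspherical manifold
by an involution,
$M\times{S^1}$ has the homology of a closed aspherical manifold,
and there are $n$-knots with aspherical knot manifold for every $n\geq3$.
\end{abstract}

\maketitle

The exterior of a nontrivial knot in $S^3$ is aspherical,
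and its boundary is $\pi_1$-injective \cite{Pa}.
Every closed 3-manifold contains a knot with these properties \cite{My}.
Knotted spheres of higher dimension behave quite differently:
if $n>1$ and an $n$-knot $K$ in $S^{n+2}$ has aspherical exterior
then its group is $\mathbb{Z}$ \cite{DV}.
The closed manifold $M(K)$ obtained by surgery on $K$ can still be aspherical,
as the torus bundles of Cappell and Shaneson show \cite{CS},
but their matrices are known to exist only in a few dimensions.
(See \cite{EIP}.)
Hillman and Howie studied the knot manifolds $M(K)$
which are Seifert fibred over 2-orbifolds \cite{HH}.
They asked for aspherical examples with $n>2$,
and pointed to the difficulty of making an aspherical manifold
have so little homology.

We shall show that the 3-dimensional picture persists in all dimensions,
once the knot is allowed to be an aspherical manifold instead of a sphere.
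Our main result is Theorem \ref{main}:
{\it every compact connected manifold $V$ of dimension at least $3$,
with empty or aspherical boundary,
contains a closed connected submanifold $N$ with a neighbourhood $N\times{D^2}$
such that $N$ and its exterior are aspherical,
and every boundary component of the exterior is $\pi_1$-injective.}
Thus an arbitrary closed manifold can be made aspherical by one
modification, along one submanifold of codimension 2.
We use this to show that every closed connected manifold of dimension at least 3
is the quotient of a closed aspherical manifold by any given nontrivial finite group,
to prove a version of the Kan-Thurston theorem \cite{KT}
for the closed manifolds $M\times{S^1}$,
and to construct aspherical knot manifolds in all higher dimensions.

In dimension 3 the theorem is due to Myers \cite{My}.
In dimension 4 there are links of tori in $S^4$
with hyperbolic complement \cite{Iv,IRT},
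but we have found no statement for arbitrary manifolds in any dimension above 3.
The closest general result is Gromov's hyperbolization
\cite[\S3.4]{Gr}, \cite{DJ}.
This may be viewed as a modification along many submanifolds of codimension 2,
which cross each other.
We follow Gromov's induction over cubes,
and treat boundaries by coning them off, as in \cite{DJW}.
The new ingredient is a knotted pair of pants in the 4-ball,
which replaces a pair of crossings without changing the ambient manifold
and without destroying asphericity.
In building it we use knot surgery on tori \cite{FS},
and we take the idea of adding pieces of Euler characteristic 0
to a piece of Euler characteristic 1 from \cite{Lu}.

The question of \cite{HH} is not answered in the form in which it was put.
The most that we can say is that some of our knot manifolds are unions of two
Seifert fibred pieces, with bases of high dimension.

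All manifolds and embeddings are PL,
and \cite{RS} is our reference for collars, collapses and balls.
We write $I=[0,1]$, and $P$ is always a pair of pants.

\section{graphs of spaces}

A space is {\it aspherical\/} if each of its components is,
and a map is {\it incompressible\/} if it is injective on fundamental groups
for every choice of basepoint.
A pair $(X,A)$ is {\it aspherical\/} if $X$ and $A$ are aspherical
and $A$ is incompressible in $X$.
The empty set is allowed.
Homotopies of paths keep the endpoints fixed.

Let $Y$ be obtained from a (possibly disconnected) complex $X$
by attaching cylinders $C\times{I}$ along embeddings of their ends,
whose images may overlap.
Suppose that each end gives an aspherical pair $(X,C)$.
Then $(Y,X)$ is an aspherical pair.
A path in $Y$ with endpoints in $X$ is homotopic to one of the form
$a_0e_1a_1\dots{e_k}a_k$,
where the $a_i$ lie in $X$ and each $e_i$ crosses a cylinder along a segment
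$\{c\}\times{I}$.
This is {\it reduced\/} if,
whenever $e_i$ and $e_{i+1}$ cross the same cylinder in opposite directions,
$a_i$ is not homotopic in $X$ into the end of that cylinder which contains its endpoints.
Every such path is homotopic to a reduced one,
and a reduced path with $k>0$ is not homotopic into $X$.
(See \cite{SW}.)
A union of complexes along a common subcomplex is homotopy equivalent
to a space of this form, and we shall not distinguish between them.

\begin{Def}
A square $(X;A,X',A')$ consists of subspaces $A$ and $X'$ of $X$
and a subspace $A'$ of $A\cap{X'}$.
It is aspherical if all four spaces are aspherical and incompressible in $X$,
and every path in $X'$ with endpoints in $A'$ which is homotopic in $X$ into $A$
is homotopic in $X'$ into $A'$.
\end{Def}

If $(X,A)$ and $(Z,B)$ are aspherical pairs then
$(X\times{Z};A\times{Z},X\times{B},A\times{B})$ is an aspherical square.
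The product of an aspherical square with an aspherical space is again an aspherical square.

\begin{lemma}\label{squares}
\begin{enumerate}
\item Let $Y'\subset{Y}$ be obtained from an aspherical pair $(X,X')$
by attaching cylinders $C'\times{I}\subset{C}\times{I}$.
If each end of each cylinder gives an aspherical square $(X;C,X',C')$
then $(Y,Y')$ is an aspherical pair.
\item Let $A'=A\cap{X'}$.
If the pairs $(X,A)$, $(A,A')$ and $(X\cup_AX,X'\cup_{A'}X')$ are aspherical
then so is the square $(X;A,X',A')$.
\item Let $W$ be a manifold with $\partial{W}=A\cup{A^*}$, and let $A'=A\cap{A^*}$.
If the pairs $(W,\partial{W})$, $(A,A')$ and $(A^*,A')$ are aspherical
then so is the square $(W;A,A^*,A')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Both spaces are aspherical.
A reduced loop in $Y'$ is also reduced in $Y$, by the definition of an aspherical square,
and $X'$ is incompressible in $Y$.

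(2) The space $X'$ is a retract of its double.
Hence it is aspherical and incompressible in the double of $X$, and so in $X$.
Let $a$ be a path in $X'$ with endpoints in $A'$ which is not homotopic in $X'$ into $A'$.
Then $a$ followed by the reverse of its mirror image is a reduced loop in the double of $X'$.
It is therefore essential in the double of $X$,
and so $a$ is not homotopic in $X$ into $A$.

(3) The spaces $A$, $A^*$ and $A'$ are incompressible in $\partial{W}$, and so in $W$.
If a path $a$ in $A^*$ with endpoints in $A'$ is homotopic in $W$ into $A$
then it is so in $\partial{W}$.
Thus the path which leaves $A$, follows $a$ and returns to $A$ is not reduced,
and $a$ is homotopic in $A^*$ into $A'$.
\end{proof}

The next lemma is used to make a boundary incompressible
when its two halves already are.

\begin{lemma}\label{corner}
Let $Z$ be aspherical, and let $B\subset{A_\pm}\subset{Z}$ be aspherical
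and incompressible in $Z$.
Let $(U,B\times{S^1})$ be an aspherical pair,
and let $Z^*$ be the union of $Z$ and $U$ along $B=B\times\{1\}$.
Then $Z^*$ is aspherical, and the map
\[
A_+\cup(B\times{I})\cup{A_-}\to{Z^*}
\]
which is the inclusion on each $A_\pm$ and wraps the cylinder once around $B\times{S^1}$
is incompressible.
\end{lemma}

\begin{proof}
The pair $(Z^*,Z)$ is aspherical,
so we need only consider reduced loops $a_0e_1\dots{e_ka_k}$ with $k>0$.
If $0<i<k$ then $a_i$ is not homotopic into $B$ in $A_\pm$,
and so is not homotopic into $B$ in $Z$.
Each $e_i$ becomes a visit to $U$ along a circle $\{b\}\times{S^1}$,
which is not homotopic into $B$ in $U$.
Thus the image of the loop is reduced.
\end{proof}

Suppose that $Z$ and $U$ are manifolds, with $\partial{Z}=A_+\cup_BA_-$ and
$\partial{U}=B\times{S^1}$.
We may then form $Z^*$ by identifying $B\times{J}$ with a bicollar of $B$ in $\partial{Z}$,
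where $J$ is an arc in $S^1$.
This gives a manifold with boundary homeomorphic to $\partial{Z}$,
and the map in the lemma is the inclusion of the boundary.

\begin{Def}
A tangle in a manifold $V$ is a compact proper submanifold $N$ of codimension $2$,
together with a product neighbourhood $N\times{D^2}$
which meets $\partial{V}$ in $\partial{N}\times{D^2}$.
The boundary of its exterior $X=X(N)$ is the union of
$\partial_0X=X\cap\partial{V}$ and $\partial_1X=N\times{S^1}$.
The tangle is aspherical if the square
$(X;\partial_0X,\partial_1X,\partial{N}\times{S^1})$ is aspherical.
It is a link if $\partial{N}$ is empty,
and a knot if moreover $N$ is nonempty and connected.
\end{Def}

Thus a link is aspherical if and only if $(X,\partial{X})$ is an aspherical pair,
and the boundary of an aspherical tangle is an aspherical link in $\partial{V}$.
Homeomorphisms between tangles are required to preserve the product neighbourhoods.
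The three parts of Lemma \ref{squares} have the following consequences.

\begin{enumerate}
\item[(T1)] A link in a closed manifold which is obtained by gluing aspherical tangles
along their boundaries is aspherical.
\item[(T2)] A tangle is aspherical if its boundary and its double are aspherical links
and $(X,\partial_0X)$ is an aspherical pair.
\item[(T3)] A tangle $N$ is aspherical if its boundary is an aspherical link
and $(N,\partial{N})$ and $(X,\partial{X})$ are aspherical pairs.
\end{enumerate}

\section{a pair of pants in the 4-ball}

Let $a_1,a_2,a_3$ and $b_1,b_2,b_3$ be the boundary circles
of the first and second factors of $P\times{P}$.
The boundary of $P\times{P}$ is the union of six {\it faces\/}
$a_i\times{P}$ and $P\times{b_j}$,
which meet along nine tori $T_{ij}=a_i\times{b_j}$.
The faces are incompressible in $P\times{P}$,
and the tori are incompressible in the faces.

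For $i,j\leq2$ let $R_{ij}$ be a solid torus with boundary $T_{ij}$.
We take the meridian of $R_{11}$ to be $a_1$,
and the meridians of the other three to be $a_i+b_j$.
Attach each {\it handle\/} $R_{ij}\times{I}$ to $P\times{P}$
along a bicollar $T_{ij}\times{I}$ of $T_{ij}$ in the boundary,
and let $\Delta_0$ be the resulting 4-manifold.

\begin{lemma}\label{ball}
$\Delta_0$ is a $4$-ball.
\end{lemma}

\begin{proof}
It suffices to show that $\Delta_0$ is collapsible.
The first factor $P$ collapses to $G=a_1\cup{e}\cup{a_2}$,
where $e$ is an arc from $x_1\in{a_1}$ to $x_2\in{a_2}$.
The second collapses to $G'=b_1\cup{e'}\cup{b_2}$,
where $e'$ is an arc from $y_1\in{b_1}$ to $y_2\in{b_2}$.
Hence $\Delta_0$ collapses to the union of $G\times{G'}$ and the four solid tori $R_{ij}$.

Each $R_{ij}$ collapses through its boundary torus to the union of the circles
$a_i\times{y_j}$ and $x_i\times{b_j}$ and a 2-cell $d_{ij}$.
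The cell $d_{11}$ is attached along $a_1\times{y_1}$,
while each of the others runs once over both circles.
What remains is the union of $e\times{e'}$,
the four annuli $a_i\times{e'}$ and $e\times{b_j}$, and the cells $d_{ij}$.
The circle $x_1\times{b_1}$ is now free, and we may collapse
\[
e\times{b_1},\quad{d_{21}},\quad{a_2}\times{e'},\quad{d_{22}},\quad
e\times{b_2},\quad{d_{12}},\quad{a_1}\times{e'},\quad{d_{11}},
\]
in this order. This leaves the disc $e\times{e'}$.
\end{proof}

\begin{lemma}\label{W}
There is a compact $4$-manifold $W$ with $\partial{W}=\partial(P\times{P})$
such that $(W,\partial{W})$ is an aspherical pair
and the union $\Delta$ of $W$ with the four handles is a $4$-ball.
\end{lemma}

\begin{proof}
Push the nine tori $T_{ij}$ a little way into the faces $a_i\times{P}$,
so that they miss the handles, and let $B$ be their union.
Then $B$ lies in $\partial\Delta_0$,
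and it divides $\partial(P\times{P})$ into copies $A_+$ and $A_-$ of
$\partial{P}\times{P}$ and $P\times\partial{P}$.
Let $X_0$ be the exterior of the trefoil knot,
and let $U$ be the union of nine copies of $S^1\times{X_0}$.
For any identification of $\partial{U}$ with $B\times{S^1}$,
Lemma \ref{corner} gives a manifold $W=(P\times{P})\cup{U}$
such that $(W,\partial{W})$ is aspherical.

We choose the identifications one at a time, so as to keep a 4-ball at each stage.
Let $T$ be a component of $B$.
Attaching $T\times{D^2}$ along $T\times{J}$ does not change the ball,
and we must replace $T\times{D^2}$ by $S^1\times{X_0}$.
Since $T$ bounds a solid torus in the boundary 3-sphere,
the parallel torus $T\times\{0\}$ has the form $S^1\times{O}$
in a copy of $S^1\times{D^3}$ in the ball,
where $O$ is an unknotted circle in $D^3$.
Replace a neighbourhood of $O$ by $X_0$,
matching the meridian and longitude of $O$
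with the longitude and meridian of the trefoil, respectively.
The result is a once-punctured 3-sphere, and so is again $D^3$.
Taking the product with $S^1$, we see that the 4-ball is unchanged.
\end{proof}

Let $p$ and $q$ be points in the interior of $D^2$,
with disjoint disc neighbourhoods $D_p$ and $D_q$,
and identify $P$ with the closure of $D^2\setminus(D_p\cup{D_q})$.
The link
\[
\Lambda=(S^1\times\{p,q\})\cup(\{0\}\times{S^1})
\]
in $\partial(D^2\times{D^2})$ has the product neighbourhood
$(S^1\times(D_p\cup{D_q}))\cup(D^2\times{S^1})$,
for any parametrizations of $D_p$ and $D_q$.
Its exterior is $S^1\times{P}$, and so it is aspherical.
It bounds three discs, with two crossing points.

\begin{lemma}\label{pants}
For suitable parametrizations of $D_p$ and $D_q$,
the link $\Lambda$ bounds an aspherical tangle $\Sigma$ in $D^2\times{D^2}$
which is a pair of pants.
\end{lemma}

\begin{proof}
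The cores of the handles are four annuli $A_{ij}$ in $\Delta$, with exterior $W$.
The 3-sphere $\partial\Delta$ is the union of the six faces
(less the attaching regions of the handles) and the eight ends of the handles.
One end of $R_{ij}\times{I}$ is adjacent to $a_i\times{P}$,
and the other is adjacent to $P\times{b_j}$.
We regard each face as a circle bundle over $P$.

The fibre of $P\times{b_1}$ meets the meridians of $R_{11}$ and $R_{21}$ once.
Hence the fibration extends over the two adjacent ends,
and their union with the face is $D^2\times{S^1}$,
the two cores being fibres.
The product of a half twist of $D^2$ with the identity of $S^1$
exchanges the two ends, preserves the orientation of the fibres
and fixes the boundary.
The same applies to the face $a_2\times{P}$, with $R_{21}$ and $R_{22}$,
and to the face $P\times{b_2}$, with $R_{22}$ and $R_{12}$.
The three solid tori $D^2\times{S^1}$ are disjoint.
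Let $\psi$ be the homeomorphism of $\partial\Delta$ given by the three half twists.

Now consider the face $a_1\times{P}$.
The fibration extends over the adjacent end of $R_{12}\times{I}$,
whose core $c$ is a fibre.
The fibres are meridians of the adjacent end of $R_{11}\times{I}$,
whose core we call $k$.
Let $\gamma$ be an arc in $P$ with endpoints on $b_1$ which separates $b_2$ from $b_3$.
The annulus $a_1\times\gamma$ and two meridian discs for $k$ form a 2-sphere.
This divides $\partial\Delta$ into 3-balls $B_1$ and $B_2$, with $c\subset{B_1}$.
The ball $B_1$ is swept out by rotating a half disc about the arc $k\cap{B_1}$,
and $c$ is an orbit of the rotation.
The support of $\psi$ lies in $B_2$.

Take a second copy $\Delta'$ of $\Delta$, and identify $B_2$ with $B_2'$ by means of $\psi$.
The result is a 4-ball, whose boundary is the double of $B_1$.
The annuli fit together to give a surface $\Sigma$,
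whose boundary consists of the double of $k\cap{B_1}$ and the two orbits $c$ and $c'$.
Thus we may identify the ball with $D^2\times{D^2}$ so that $\partial\Sigma=\Lambda$.
The half twists join the annuli into two long annuli
\[
A_{11}\cup{A'_{21}}\cup{A_{22}}\cup{A'_{12}}\quad\mathrm{and}\quad
{A'_{11}}\cup{A_{21}}\cup{A'_{22}}\cup{A_{12}},
\]
which run from $k$ to $c'$ and from $k'$ to $c$.
These are joined along the arc $k\cap{B_2}$, and so $\Sigma$ is a pair of pants.

An orientation of $\Sigma$ induces opposite orientations on $k$ and on its copy $k'$,
since they share an arc.
The two long annuli carry orientations from one end to the other in the same way,
since $\psi$ and $\psi^{-1}$ have the same effect on the oriented cores.
Hence $c$ and $c'$ are oppositely oriented orbits,
and the linking numbers between the components of $\partial\Sigma$ sum to 0.
Therefore the normal Euler number of $\Sigma$ relative to the zero framings of $\Lambda$ is 0.
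As $\Sigma$ is connected,
the given product neighbourhood of $\Lambda$ extends over $\Sigma$,
once $D_p$ and $D_q$ are suitably oriented.

The exterior $E$ of $\Sigma$ is the union of two copies of $W$ along $C=W\cap{B_2}$.
Let $C^*$ be the closure of $\partial{W}\setminus{C}$,
so that $\partial{E}$ is the union of two copies of $C^*$ along $\partial{C}$.
Six components of $\partial{C}$ bound ends of handles.
The seventh contains $a_1\times\gamma$, and is parallel to $T_{13}$.
Thus $C$ and $C^*$ are obtained by cutting $\partial(P\times{P})$ along tori parallel to
some of the $T_{ij}$,
and so $(C,\partial{C})$ and $(C^*,\partial{C})$ are aspherical pairs.
The square $(W;C,C^*,\partial{C})$ is aspherical, by part (3) of Lemma \ref{squares},
and so $(E,\partial{E})$ is aspherical, by part (1).
The result follows from (T3).
\end{proof}

\section{tangles in products}

\begin{lemma}\label{disc}
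Let $Q$ be a nonempty aspherical link in a closed connected manifold $B$.
Then $Q\times{S^1}$ bounds a connected aspherical tangle in $B\times{D^2}$.
\end{lemma}

\begin{proof}
Write $B\times{D^2}=(X(Q)\times{D^2})\cup(Q\times{D^2}\times{D^2})$, and let
\[
N=(X(Q)\times\{p,q\})\cup(Q\times\Sigma),
\]
where $\Sigma$ is as in Lemma \ref{pants}.
This is a tangle with boundary $Q\times{S^1}$,
and it is connected since $X(Q)$ and $\Sigma$ are.
The pair $(N,\partial{N})$ is aspherical,
since $Q\times{S^1}$ is incompressible in $X(Q)$ and $\partial\Sigma$ is incompressible
in $\Sigma$.
If $E$ is the exterior of $\Sigma$ then the exterior of $N$ and its boundary are
\[
U=(X(Q)\times{P})\cup(Q\times{E})\quad\mathrm{and}\quad
\partial{U}=(X(Q)\times\partial{P})\cup(Q\times\partial_1E).
\]
The two parts of $U$ meet along $\partial{X(Q)}\times{P}=Q\times\partial_0E$.
On the first side we have the square given by the product of the pairs
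$(X(Q),\partial{X(Q)})$ and $(P,\partial{P})$.
On the second we have the product of $Q$ with the square of $\Sigma$.
Both are aspherical, and so $(U,\partial{U})$ is aspherical,
by part (1) of Lemma \ref{squares}.
Now apply (T3).
\end{proof}

Part (2) of the next lemma is our substitute for Gromov's product with an interval.
Part (1) is needed only to obtain knots rather than links.

\begin{lemma}\label{interval}
Let $S$ be a closed manifold which is the union of two manifolds $A_+$ and $A_-$
with connected common boundary $B$.
Let $N$ be a link in $S$ such that $N_\pm=N\cap{A_\pm}$ are aspherical tangles,
with nonempty common boundary $Q$. Then
\begin{enumerate}
\item $N\times\partial{I}$ bounds an aspherical tangle in $S\times{I}$,
which joins each component of $N\times\{0\}$ to the corresponding component of
$N\times\{1\}$; and
\item if $(A_-,N_-)$ is the mirror image of $(A_+,N_+)$ then $(S,N)$ is the boundary of
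an aspherical tangle in a manifold homeomorphic to $A_+\times{I}$.
\end{enumerate}
In each case every component of the tangle meets the boundary,
and all the components of $N$ which meet $B$ lie in one component of the tangle.
\end{lemma}

\begin{proof}
Let $J_+$ and $J_-$ be disjoint arcs in $\partial{D^2}$.
In case (1), attach both $A_+\times{I}$ and $A_-\times{I}$ to $B\times{D^2}$,
by identifying their subsets $B\times{I}$ with $B\times{J_+}$ and $B\times{J_-}$.
The result is homeomorphic to $S\times{I}$.
In case (2), attach only $A_+\times{I}$.
The result is homeomorphic to $A_+\times{I}$.
In each case we take the union of the tangle of Lemma \ref{disc}
with the products $N_\pm\times{I}$ that are present.
Using collars of $(B,Q)$ in $(A_\pm,N_\pm)$, we see that its boundary is as stated.
The assertions about components hold because the tangle in $B\times{D^2}$ is connected.

We shall apply (T2). The link $N$ is aspherical, by (T1).
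The exterior $X$ of our tangle is obtained by attaching the spaces $X(N_\pm)\times{I}$
to the exterior $U$ of Lemma \ref{disc}, along copies of $X(Q)$.
Hence it is aspherical.
In case (2), $\partial_0X$ is incompressible by Lemma \ref{corner},
with $X(N_+)$ in the roles of $Z$, $A_+$ and $A_-$.
In case (1), each end of $\partial_0X$ has the form
$X(N_+)\cup(X(Q)\times{I})\cup{X(N_-)}$.
A crossing of the cylinder becomes a passage through $U$,
which enters and leaves by different copies of $X(Q)$.
Thus reduced loops remain reduced, and again $\partial_0X$ is incompressible.

We may assume that the tangle in $B\times{D^2}$ is a product over a collar of
$\partial{D^2}$.
The double of our tangle is then the union of the products $(A_\pm,N_\pm)\times{S^1}$
that are present, two copies of the tangle of Lemma \ref{disc},
and $(B,Q)\times{F}$,
where $F$ is a sphere with four holes in case (1) and three holes in case (2).
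These tangles are all aspherical, and so the double is aspherical, by (T1).
\end{proof}

\section{tangles in cubes}

Fix a cube $\square=I^m$.
A {\it cube complex\/} is a cell complex $L$, possibly infinite,
with a cellular map to $\square$ which carries each closed cell
homeomorphically onto a face.

\begin{Def}
An $n$-pattern is a choice of an aspherical tangle $N_\tau$ in each face $\tau$
of $\square$ of dimension at most $n$, such that
$(N_\tau\times{D^2})\cap\sigma=N_\sigma\times{D^2}$,
with the same parametrization, whenever $\sigma$ is a face of $\tau$.
\end{Def}

Faces of dimension 0 or 1 have empty tangles.
An $n$-pattern pulls back to a subspace $N_L\times{D^2}$
of each cube complex $L$ of dimension at most $n$.
Let $X(L)$ be the complement of the open subset $N_L\times{int}D^2$,
and let $Y(L)=N_L\times{S^1}$.
If $L$ is a manifold then so is $N_L\times{int}D^2$.
Hence so is $N_L$,
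since a polyhedron whose suspension is a PL sphere or ball is itself a PL sphere or ball.
In this case $N_L$ is a tangle, with exterior $X(L)$.

\begin{lemma}\label{complex}
Given an $n$-pattern, a cube complex $L$ of dimension at most $n$ and a subcomplex $L'$,
the square $(X(L);X(L'),Y(L),Y(L'))$ is aspherical.
\end{lemma}

\begin{proof}
We use induction on the dimension $d$ of $L$, the case $d=0$ being clear.
Let $L_0$ be the $(d-1)$-skeleton.
Then $X(L)$ is obtained from $X(L_0)$ by attaching $X(\tau)$ along $X(\partial\tau)$,
for each $d$-cell $\tau$, and $Y(L)$ is obtained from $Y(L_0)$ in the same way.
The squares for $(L_0,\partial\tau)$ are aspherical by induction,
and those for $(\tau,\partial\tau)$ are aspherical by hypothesis.
Hence $(X(L),Y(L))$ is an aspherical pair, by part (1) of Lemma \ref{squares}.

The pair $(X(L_0),X(L'\cap{L_0}))$ is aspherical, by induction.
We apply part (1) of Lemma \ref{squares} again, with $C=X(\partial\tau)$,
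taking $C'=C$ if $\tau$ is in $L'$ and $C'=\emptyset$ otherwise.
This shows that $(X(L),X(L'))$ is an aspherical pair.

The first of these conclusions applies also to the cube complexes $L'$ and $L\cup_{L'}L$.
The result now follows from part (2) of Lemma \ref{squares}.
\end{proof}

We shall need the following part of Theorem 1.1 of \cite{My}.
{\it Let $J$ be a nonempty compact proper $1$-manifold in a compact connected $3$-manifold,
which meets each boundary sphere at least twice and each boundary projective plane
at least once.
Then $J$ is homotopic, relative to $\partial{J}$,
to a proper $1$-manifold whose exterior $X$ is $P^2$-irreducible and boundary irreducible,
and contains a two-sided proper incompressible surface.}
The pair $(X,\partial{X})$ is then aspherical, by the Loop and Sphere Theorems.

\begin{lemma}\label{pattern}
For each $n\geq4$ there is an $n$-pattern such that $N_\tau$ is nonempty
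if $\tau$ has dimension at least $2$, and is connected if $\tau$ has dimension $n$.
\end{lemma}

\begin{proof}
We begin with a 3-pattern.
In each 2-face take the centre, with a small square neighbourhood,
parametrized in the same way on parallel faces.
In each 3-face take three disjoint arcs joining the centres of opposite faces,
chosen by Myers' theorem so that $(X,\partial{X})$ is aspherical.
The product neighbourhoods extend over these arcs, since the cube is orientable,
and the tangle is aspherical by (T3).

Now let $n\geq4$, and suppose that we have an $(n-1)$-pattern,
which is the one just described if $n=4$, and is as in the lemma if $n>4$.
Subdivide $\square$ by the hyperplanes $u_i=\frac12$, and let
\[
\kappa(u_1,\dots,u_m)=(|2u_1-1|,\dots,|2u_m-1|).
\]
Then $\kappa$ makes the subdivided $(n-1)$-skeleton into a cube complex.
Pulling back by $\kappa$ gives a new $(n-1)$-pattern, by Lemma \ref{complex}.
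We shall extend this new pattern over each $n$-face $\tau$.

Let $S=\partial\tau$ and $N=N_S$.
For each coordinate $u_i$ which varies on $\tau$,
the equator $B_i=S\cap\{u_i=\frac12\}$ divides $S$ into two balls.
These are subcomplexes of the subdivision,
and so they meet $N$ in aspherical tangles, by Lemma \ref{complex}.
The two tangles are mirror images, since $\kappa$ is invariant under $u_i\mapsto1-u_i$.
The equator is a sphere of dimension at least 2, and so it is connected and meets $N$.
Thus both parts of Lemma \ref{interval} apply.
We use part (2) for one equator, and part (1) for each of the others.
This gives a ball and $n-1$ shells $S\times{I}$,
each containing an aspherical tangle.
Their union is a ball with boundary $S$, which we identify with $\tau$.
The union $N_\tau$ of the tangles has boundary $N$.
Its double is aspherical, by (T1).
Its exterior is aspherical, and contains the exterior of the outermost shell incompressibly.
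Hence $N_\tau$ is aspherical, by (T2).

It remains to show that $N_\tau$ is connected.
Each of its components meets $N$,
and two components of $N$ which meet the same equator lie in one component of $N_\tau$.
If $n>4$ then $N$ is connected,
for the tangles in the $(n-1)$-cells of the subdivided sphere $S$ are connected
and meet all the $(n-2)$-faces of these cells.
If $n=4$ then $N$ is a union of arcs, each of which joins an equator to a 2-face of $\tau$.
Thus every component of $N$ meets some equator.
If $i\not=j$ then a point of $N$ in the 2-face $u_i=u_j=1$ lies on two such arcs.
The one in the face $u_j=1$ ends on $B_i$, and the one in the face $u_i=1$ ends on $B_j$.
Hence some component of $N$ meets both $B_i$ and $B_j$, and so $N_\tau$ is connected.
\end{proof}

\section{aspherical knots}

\begin{theorem}\label{main}
Let $V$ be a compact connected manifold of dimension $n\geq3$,
whose boundary is empty or has aspherical components.
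Then $V$ contains an aspherical knot.
That is, there is a closed connected $(n-2)$-manifold $N$,
with a neighbourhood $N\times{D^2}$ in the interior of $V$, such that
\begin{enumerate}
\item $N$ and the exterior $X(N)$ are aspherical; and
\item $N\times{S^1}$ and each component of $\partial{V}$ are incompressible in $X(N)$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $n=3$ we apply Myers' theorem to a null-homotopic circle.
Suppose that $n\geq4$.
Triangulate $V$, and let $K$ be the simplicial complex obtained by adding a cone $cS$
on each component $S$ of $\partial{V}$.
If $K$ has $m$ vertices then its cubical subdivision is the subcomplex
\[
\{u\in{I^m}\mid\max{u_i}=1,~\{i\mid{u_i>0}\}~\mathrm{spans~a~simplex~of}~K\}
\]
of $\square=I^m$.
Take an $n$-pattern as in Lemma \ref{pattern}, and let $N=N_K$.
Then $N\times{D^2}$ misses the vertices.
Deleting small open cone neighbourhoods of the cone points from $K$ leaves a copy of $V$,
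in which $N$ is a link.
It is a knot, since any two $n$-cells of $K$ are connected by a chain of $n$-cells
meeting along $(n-1)$-cells.

We shall use the superscript $-$ to denote deletion of these neighbourhoods.
Thus the exterior of $N$ is $X(K)^-$.
By Lemma \ref{complex}, $N\times{S^1}$ is aspherical and is incompressible in $X(K)$,
and so in $X(K)^-$.
If $V$ is closed the same lemma completes the proof.

Otherwise, let $\widetilde{S}$ be the universal cover of a component $S$ of $\partial{V}$.
The cone $c\widetilde{S}$ is a cube complex, by means of the projection to $cS$,
and $X(c\widetilde{S})^-$ is a covering space of $X(cS)^-$.
The space $X(c\widetilde{S})$ is obtained from $X(c\widetilde{S})^-$ by adding a cone
on the contractible space $\widetilde{S}$,
and so the two are homotopy equivalent.
Hence $(X(c\widetilde{S})^-,X(\widetilde{S}))$ is an aspherical pair,
by Lemma \ref{complex}, and therefore so is $(X(cS)^-,X(S))$.
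The copy of $S$ which surrounds the cone point is also incompressible in $X(cS)^-$,
since its preimage in the covering space is simply connected.

Finally, $X(K)^-$ is obtained by attaching the spaces $X(cS)^-$ to $X(V)$,
along the subspaces $X(S)$.
The pairs $(X(V),X(S))$ are aspherical, by Lemma \ref{complex}.
Hence $X(K)^-$ is aspherical, and contains each $X(cS)^-$ incompressibly.
\end{proof}

If $V$ is smooth then $N$ may be taken to be a smooth submanifold,
by the product theorem of smoothing theory \cite{HM}.
In particular, every closed connected smooth 4-manifold contains a connected smooth surface
with aspherical complement.

\begin{cor}
Let $L$ be a link in a closed connected manifold of dimension at least $3$,
and suppose that the components of $L$ are aspherical manifolds.
Then $L$ can be made into an aspherical link by adding one component.
\end{cor}

\begin{proof}
Apply the theorem to the exterior of $L$.
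\end{proof}

\begin{cor}
Let $M$ be a closed connected manifold of dimension at least $3$,
and let $G$ be a nontrivial finite group.
Then $M$ is the orbit space of an action of $G$ on a closed connected aspherical manifold,
branched over parallel copies of a knot.
\end{cor}

\begin{proof}
Let $N$ be an aspherical knot in $M$.
There is a connected branched covering $F\to{D^2}$ with group $G$
which is trivial over $\partial{D^2}$.
(Use a pair of branch points with monodromies $g$ and $g^{-1}$,
for each $g$ in a generating set.)
Since $F$ has $|G|>1$ boundary components, $(F,\partial{F})$ is an aspherical pair.
Hence $(G\times{X(N)})\cup(N\times{F})$ is aspherical,
and it is connected, with orbit space $M$.
\end{proof}

\section{knot manifolds}

A knot $N$ can also be used to make $M\times{S^1}$ aspherical without changing its homology.

\begin{theorem}\label{product}
Let $M$ be a closed connected manifold of dimension at least $3$,
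and let $k$ be a nontrivial knot in $S^3$.
Then there are a closed aspherical manifold $M_k$ and a map $f:M_k\to{M}\times{S^1}$
such that
\begin{enumerate}
\item $f$ induces isomorphisms on homology,
for all local coefficient systems pulled back from $M$;
\item if $k$ has Alexander polynomial $1$ then this holds for all
local coefficient systems on $M\times{S^1}$;
\item $\pi_1(M)$ is the quotient of $\pi_1(M_k)$ by the normal closure of one element; and
\item if $k$ is fibred then $M_k$ fibres over $S^1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $N$ be an aspherical knot in $M$, and let $X(k)$ be the exterior of $k$.
There is a map $g:X(k)\to{D^2}\times{S^1}$ which is an integral homology equivalence
and a homeomorphism on the boundary,
and which takes a longitude to $\partial{D^2}\times\{1\}$
and a meridian to $\{1\}\times{S^1}$.
We use it to identify the boundaries in
\[
M_k=(X(N)\times{S^1})\cup(N\times{X(k)}).
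\]
This is aspherical, since both pieces are aspherical and have incompressible boundary.
Let $f$ be the identity on the first piece and $1\times{g}$ on the second.

A coefficient system pulled back from $M$ restricts on $N\times{D^2}\times{S^1}$
to one pulled back from $N$.
Thus (1) follows from the K\"unneth theorem and the Mayer-Vietoris sequence.
If $k$ has Alexander polynomial 1 then $g$ lifts to a homology equivalence
of the infinite cyclic covers, and (2) follows in the same way.

Let $t$ be the loop $\{x\}\times{S^1}$, for some $x$ in the interior of $X(N)$.
It is freely homotopic to a meridian of $k$, which normally generates $\pi_1(X(k))$.
Hence killing $t$ gives the group of $X(N)\cup(N\times{D^2})=M$, by Van Kampen's theorem.
If $k$ is fibred then the fibration of $X(k)$ agrees on the boundary with the projection
of $X(N)\times{S^1}$ to $S^1$, and $t$ is a section of the resulting fibration.
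\end{proof}

In the next result an $n$-knot is a locally flat $n$-sphere $K$ in $S^{n+2}$,
with group $\pi{K}$ and knot manifold $M(K)$.

\begin{cor}\label{knots}
Let $n\geq3$, and let $k$ be a nontrivial knot in $S^3$.
Then there is an $n$-knot $K$ such that $M(K)$ is aspherical
and $K$ has the same first Alexander module as $k$.
If $k$ is fibred then so is $K$.
In particular, there are infinitely many $n$-knot groups which are $PD_{n+2}$-groups.
\end{cor}

\begin{proof}
Take $M=S^{n+1}$ in the theorem.
Then $M_k$ has the homology of $S^{n+1}\times{S^1}$,
and the loop $t$ normally generates $\pi_1(M_k)$.
Surgery on $t$ gives a homotopy $(n+2)$-sphere, which is $S^{n+2}$ since $n\geq3$.
The cocore of the surgery is an $n$-knot $K$ with $M(K)=M_k$ and $\pi{K}\cong\pi_1(M_k)$.
If $k$ is fibred then deleting a neighbourhood of the section $t$
gives a fibration of the exterior of $K$.

Let $A$ be the Alexander module of $k$, and lift $f$ to the infinite cyclic covers.
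The relative homology of the lifted map in degree $i$ is $H_{i-2}(N;A)$,
by excision and the K\"unneth theorem.
Since $N$ is connected and $S^{n+1}\times\mathbb{R}$ is 2-connected,
it follows that $\pi{K}'/\pi{K}''\cong{A}$.
\end{proof}

\section{seifert fibrations?}

If $k$ is a torus knot then $X(k)$ is Seifert fibred over a disc with two cone points.
The knot manifold of Corollary \ref{knots} is then the union of two Seifert fibred pieces
$X(N)\times{S^1}$ and $N\times{X(k)}$, with general fibre $S^1$,
whose fibrations disagree along $N\times{S^1}\times{S^1}$.
Thus asphericity is no obstacle to being a knot manifold in any higher dimension.
We do not know whether an aspherical knot manifold with $n>2$
can be Seifert fibred over a 2-orbifold,
and our methods say nothing about the questions in \cite{HH}
on 2-orbifold groups of weight 1.

Our construction gives little control over the topology of $N$.
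The exteriors have many free abelian subgroups of rank 2,
whereas Myers' knots are atoroidal.
Does every closed manifold of dimension at least 4 contain an aspherical knot
whose group is hyperbolic relative to its peripheral subgroup?

\end{document}
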